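# The moduli space of torsion-free $G_2$-structures near Joyce's orbifold $T^7/\Gamma$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Joyce's first compact manifold with holonomy $G_2$ is a resolution of a flat orbifold $T^7/\Gamma$ by twelve families of Eguchi–Hanson spaces. We determine all compact torsion-free $G_2$-manifolds that are Gromov–Hausdorff close to this orbifold. Each is diffeomorphic to Joyce's manifold, is a small perturbation of a glued structure, and is determined by its $43$ periods. All periods near those of the orbifold occur, as long as no Eguchi–Hanson space has size zero. We assume nothing about topology, curvature, or the relative sizes of the twelve bubbles. This gives a complete description of the $G_2$-moduli space near this boundary point.

**Contents.** 1 Introduction · 2 Background · 3 Harmonic Tensors with Decay on the Model Spaces · 4 Torsion-Free $G_2$-Structures on the Generalised Kummer Construction · 5 Proof of Proposition 4.4

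## 1 Introduction

Joyce obtained compact manifolds with holonomy $G_2$ by resolving flat orbifolds [Joy96, Joy00]. In his first example the singular set of $T^7/\Gamma$ consists of twelve $3$-tori. He glued in a small Eguchi–Hanson space along each of them and perturbed the resulting $G_2$-structure to a torsion-free one. Platt [Pla20] sharpened the estimate for this perturbation, so these particular metrics are well understood. A basic question remains: is *every* $G_2$-metric close to $T^7/\Gamma$ of this form, and on which parameters does it depend?

For the Kummer construction of K3 surfaces, the answer follows from Yau's theorem and the global Torelli theorem [KT87, And92]. Ozuch [Ozu22] showed that Einstein $4$-manifolds near an orbifold arise by gluing, but there the singularities are isolated. In $G_2$-geometry one has only Joyce's local Torelli theorem, which holds on neighbourhoods of uncontrolled size. The resolution theorems of [JK21, Maj25] produce particular families of metrics. Such families have been used to show that moduli spaces can be incomplete [Lan24] and have non-trivial homotopy groups [CGH25, Her26]. None of these results says which other metrics lie near the orbifold.

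In this article we answer the question for $T^7/\Gamma$. A parameter $p=(\ell,\pm\zeta_1,\dots,\pm\zeta_{12})$ consists of the side lengths $\ell\in\mathbb R^7$ of the torus and the periods $\zeta_j\in\mathbb R^3\setminus\{0\}$ of the twelve Eguchi–Hanson spaces. It defines a manifold $N_p$ with a glued $G_2$-structure $\varphi^p$. Let $P_\delta$ be the set of parameters within $\delta$ of the orbifold value $p_0$. The main result is Theorem 4.9:

**Theorem.** *There are $\delta,\epsilon,\epsilon'>0$ such that the following hold.*

1. *For every $p\in P_\delta$ the class $[\varphi^p]$ contains a torsion-free $G_2$-structure $\tilde\varphi^p$ with $\|\tilde\varphi^p-\varphi^p\|_2<\epsilon$. It is unique up to isotopy.*
2. *Every compact torsion-free $G_2$-manifold at Gromov–Hausdorff distance less than $\epsilon'$ from $T^7/\Gamma$ is isomorphic to $(N_p,\tilde\varphi^p)$ for some $p\in P_\delta$.*
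3. *Two parameters in $P_\delta$ give isomorphic $G_2$-manifolds if and only if they are related by one of the finitely many automorphisms of $T^7/\Gamma$.*

Here $\|\cdot\|_2$ is a weighted $C^2$-norm. Thus, up to a finite group, the moduli space near the orbifold is a neighbourhood of the origin in $\mathbb R^7\times(\mathbb R^3/\pm1)^{12}$ with the twelve strata $\zeta_j=0$ removed. In particular, the orbifold has no smoothing other than Joyce's manifold. Part 1 is uniform in the ratios $|\zeta_j|/|\zeta_k|$. This is beyond Joyce's existence theorem, in which the error from the largest bubble must be small compared with a power of the smallest.

The main difficulty is part 2. Complete $G_2$-manifolds with tangent cone $\mathbb R^3\times\mathbb R^4/\pm1$ at infinity need not split off $\mathbb R^3$: take the product of a line with one of the metrics in [Li19, CR21, Sze19, LM26]. So a priori the bubbles could be exotic, or concentrate near a few points of a singular torus. In the Kähler case, uniqueness questions of this kind can be approached through algebraic geometry [Sze20]. We instead use two integral identities for the Hessians of harmonic functions, one of which is special to holonomy $G_2$. Together they give a Riccati inequality, which forces the largest bubbles to be products. We then show that the periods of the bubbles are almost constant along each torus. Existence follows by a continuity method, and uniqueness from an $L^2$-identity in harmonic gauge.

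Several ideas come from earlier work. Harmonic splitting maps on neck regions are from [CC96, JN21]. That the periods should form a harmonic $1$-form is the principle behind [JK21, Don17]. Our treatment of the sign ambiguity of this form is inspired by [Tau14] and uses the inequality of [SW60]. The blow-up argument in Section 4.2 follows [Wal13, Pla20]. The identity in Section 4.3 expresses the concavity of Hitchin's functional [Hit00].

## 2 Background

We write $A\lesssim B$ if $A\le CB$ for a uniform constant $C$, and $\Delta=-\nabla^*\nabla$. The indices $a,b,c,d,e$ run from $1$ to $3$, and repeated indices are summed.

### 2.1 The Eguchi–Hanson space

Let $y$ be the coordinate on $E_0=\mathbb R^4/\pm1$, with flat hyperkähler triple $\omega_a$. Scaling and rotating the triple in [Pla20, §2.1] gives a smooth family of Eguchi–Hanson spaces $(E_\zeta,\omega_a^\zeta)$, for $\zeta\in(\mathbb R^3\setminus0)/\pm1$. Each contains a minimal $2$-sphere, the *bolt*, on which $\omega^\zeta_a$ has integral $\pm\zeta_a$. The bolt is holomorphic with normal bundle $\mathcal O(-2)$, so it has no Jacobi fields. Its complement is identified with $E_0\setminus0$, and
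$$\omega_a^\zeta=\omega_a+d\tau^\zeta_a,\qquad|\nabla^k\tau_a^\zeta|\lesssim|\zeta|^2|y|^{-3-k}\quad\text{for }|y|^2\ge|\zeta|.\tag{2.1}$$

**Theorem 2.2** ([BKN89, Kro89]). *Let $Z$ be a complete hyperkähler $4$-manifold with a chart at infinity modelled on $E_0$, in which the triple converges to $\omega_a$ at a polynomial rate, with derivatives. Then there are a unique $\pm\zeta\ne0$ and a unique isomorphism $Z\to E_\zeta$ asymptotic to the identity.*

### 2.2 $G_2$-structures

A $G_2$-structure $\varphi$ determines a metric, a cross product, and a $4$-form $\Theta(\varphi)=*\varphi$. It is torsion-free if $d\varphi=d\Theta(\varphi)=0$. Then it is parallel and Ricci-flat, and its curvature takes values in $\mathfrak g_2=\{\beta\in\Lambda^2:\beta\wedge*\varphi=0\}$. For hyperkähler $Z$, the product $\mathbb R^3\times Z$ carries
$$\varphi=dx_{123}-dx_a\wedge\omega_a,\qquad*\varphi=\mathrm{vol}_Z-\textstyle\sum_{\rm cyclic}dx_{bc}\wedge\omega_a.\tag{2.3}$$
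We write $\mathcal C=\mathbb R^3\times E_0$. By [Joy00, Prop. 10.3.5],
$$\Theta(\varphi+\chi)=*\varphi+*\big(\tfrac43\pi_1\chi+\pi_7\chi-\pi_{27}\chi\big)+O(|\chi|^2).\tag{2.4}$$

**Theorem 2.5** ([Joy00, Thm. 10.4.4]). *Let $\varphi$ be a torsion-free $G_2$-structure on a compact manifold. Every class near $[\varphi]$ contains a torsion-free $G_2$-structure which is $C^\infty$-close to $\varphi$.*

**Lemma 2.6.** *On a compact torsion-free $G_2$-manifold, every exact $3$-form is $\mathcal L_X\varphi+\chi'$, for a vector field $X$ and an exact form $\chi'\in\Omega^3_{27}$.*

*Proof.* The operator $X\mapsto\mathcal L_X\varphi=d(X\lrcorner\varphi)$ has injective symbol, so we can choose $X$ with $\chi'$ orthogonal to its image. Then $d^*\chi'\in\Omega^2_{14}$. The Green's operator $G$ preserves types, so $\beta=Gd^*\chi'$ is a coclosed form in $\Omega^2_{14}$ with $d\beta=\chi'$. Differentiating $\beta\wedge*\varphi=0$ and $\beta\wedge\varphi=\pm*\beta$ gives $\chi'\in\Omega^3_{27}$. ∎

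### 2.3 Limits of Ricci-flat manifolds

We use the following facts about non-collapsed sequences of Ricci-flat manifolds [And90, CC96, CC97, CN15].

- Under Gromov–Hausdorff convergence, volumes converge. On the regular part the convergence is smooth, and parallel forms subconverge.
- The singular set of the limit has codimension at least four.
- Harmonic functions whose Hessians tend to zero in $L^2_{\rm loc}$, and whose gradients stay bounded and independent, split a Euclidean factor off the limit.

We also use the Cheng–Yau gradient estimate, and cut-off functions on balls of radius $R$ with Laplacian $O(R^{-2})$. Finally, if $F,F'\ge0$ and $\Delta F\ge-F'$ on a non-collapsed Ricci-flat $7$-manifold, then the mean value inequality and the bound for the Green's function [LY86] give
$$F(q)\lesssim R^{-7}\int_{B(q,R)}F+\int_{B(q,R)}d(q,\cdot)^{-5}F'.\tag{2.7}$$

## 3 Harmonic Tensors with Decay on the Model Spaces

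This section contains the vanishing results used in our blow-up arguments.

**Lemma 3.1.** *Let $W$ be a tensor with harmonic components on $\mathbb R^3\times(\mathbb R^4\setminus0)$.*

1. *If $|W|\lesssim|y|^{-\gamma}+|y|^{-\gamma'}$ with $\gamma,\gamma'\in(0,2)$, then $W=0$.*
2. *If $|W|\lesssim|y|^{-1/4}+|y|^{-19/4}$, then $W=0$ in each of the following cases.*
   - *(A) $W$ is a symmetric trace-free $3$-tensor and $\nabla W$ is symmetric.*
   - *(B) $W$ is a Ricci-flat algebraic curvature tensor with values in $\mathfrak g_2$, satisfies the second Bianchi identity, and is invariant under $y\mapsto-y$.*

*Proof.* In part 1, $W$ extends harmonically across $y=0$. It is bounded by the mean value property, hence constant, hence zero. We prove part 2 in two steps, using Greek indices for the $y$-directions.

**Step 1:** *There is no non-zero solution which is independent of $x$ and homogeneous of degree $-2$, $-3$ or $-4$.*

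A homogeneous harmonic function of negative degree on $\mathbb R^4\setminus0$ has degree $-2-k$ and parity $(-1)^k$, for some $k\ge0$.

In case (A), $\partial_\alpha W_{a\cdot\cdot}=\partial_aW_{\alpha\cdot\cdot}=0$, so $W_{a\cdot\cdot}=0$. Taking homogeneous primitives at most three times gives a harmonic tensor of degree $-1$. This vanishes, so $W=0$.

In case (B), the second Bianchi identity gives $W_{ab\cdot\cdot}=0$ and $W_{a\alpha\cdot\cdot}=\partial_\alpha F_{a\cdot\cdot}$. Here $F_a$ is a $\mathfrak g_2$-valued harmonic function of degree $-1$, $-2$ or $-3$, and $F_{abc}=0$.

- The components $F_{a\beta\gamma}$ are even, so they are constant multiples of $|y|^{-2}$. They form a closed $2$-form by the first Bianchi identity, so they vanish.
- The components $F_{ab\beta}$ are odd, and $W_{a\alpha b\beta}$ is symmetric in $\alpha,\beta$. Hence $F_{ab\beta}=C_{ab}\partial_\beta|y|^{-2}$. The condition $F_a\in\mathfrak g_2$ reads $d|y|\wedge C_{ab}\omega_b=0$, so $C=0$.

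Thus $W$ is a Ricci-flat curvature tensor on $\mathbb R^4\setminus 0$. The refined Kato inequality $|\nabla|W||^2\le\frac35|\nabla W|^2$ of [BKN89] shows that $|W|^{1/3}$ is subharmonic. It is homogeneous of a degree in $(-2,0)$. Considering its maximum on the unit sphere gives $W=0$.

**Step 2:** *Removal of the singularity.*

After convolving in $x$ with a test function, we may assume that $\partial_x^kW=O(|y|^{-\gamma})$ for $|y|\le1$ and all $k$, uniformly in $x$, with $\gamma=19/4$. Suppose this holds for some non-integer $\gamma\in(2,5)$.

For fixed $x$ we have $\Delta_yW=O(|y|^{-\gamma})$. Hence $W=W_0+O(|y|^{1-\gamma})$, with the corresponding estimate for $\nabla_yW$, where $W_0$ is harmonic and homogeneous of degree $-\lfloor\gamma\rfloor$. The first order system in (A) or (B) has the form $D_yW=-D_xW=O(|y|^{-\gamma})$. So $D_yW_0=O(|y|^{-\gamma})$. This term is homogeneous of degree less than $-\gamma$, so it vanishes, and $W_0=0$ by Step 1.

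The same argument applies to $\partial_x^kW$, so we may replace $\gamma$ by $\gamma-1$. After three rounds, part 1 applies. ∎

**Lemma 3.2.** *A harmonic vector field $X$ on $\mathbb R^3\times E_\zeta$, $\zeta\neq0$, with $|\nabla X|\lesssim(1+|y|)^{-1/2}$ is parallel.*

*Proof.* The function $|\partial_{x_a}X|$ is subharmonic, and its averages over large balls tend to zero. So $X$ is independent of $x$. The $\mathbb R^3$-components are then harmonic functions on $E_\zeta$ with decaying gradient, and are constant by Bochner's formula and the maximum principle.

The $E_\zeta$-component is $O(|y|^{1/2})$. Vector fields on $E_0$ have odd components, so the Laplacian on them has no critical rate in $(-3,1)$. By [LM85] this component decays, and it vanishes by the maximum principle. ∎

## 4 Torsion-Free $G_2$-Structures on the Generalised Kummer Construction

### 4.1 Resolutions of $T^7/\Gamma$

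We use the coordinates of [Joy00, §12.2]. On $T^7=\mathbb R^7/\mathbb Z^7$ let
$$\varphi_0=dx_{123}+dx_{145}+dx_{167}+dx_{246}-dx_{257}-dx_{347}-dx_{356},$$
and let $\Gamma\cong\mathbb Z_2^3$ be generated by the maps sending $x$ to
$$\begin{gathered}(x_1,x_2,x_3,-x_4,-x_5,-x_6,-x_7),\qquad(x_1,-x_2,-x_3,x_4,x_5,\tfrac12-x_6,-x_7),\\(-x_1,x_2,-x_3,x_4,\tfrac12-x_5,x_6,\tfrac12-x_7).\end{gathered}$$
The singular set $L$ of $O=T^7/\Gamma$ consists of twelve tori $L_j$, each with a neighbourhood isometric to $T^3\times B^4/\pm1$. We scale $\varphi_0$ once and for all so that balls of radius $10^4$ centred on $L$ are isometric to balls in $\mathcal C$.

There are no non-zero $\Gamma$-invariant constant vector fields, so $\mathcal G=\operatorname{Aut}(O,\varphi_0)$ is finite. The invariant constant $3$-forms are spanned by the seven terms of $\varphi_0$. Those near $\varphi_0$ are the forms $\varphi_\ell=\operatorname{diag}(\ell)^*\varphi_0$ with $\ell$ near $(1,\dots,1)$.

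Let $P_\delta$ be the connected $43$-dimensional manifold of parameters $p=(\ell,\pm\zeta_1,\dots,\pm\zeta_{12})$ with $|\ell_k-1|<\delta$ and $0<|\zeta_j|<\delta$. We write $p\to p_0$ if $\ell\to(1,\dots,1)$ and all $\zeta_j\to0$.

Near $L_j$, take linear coordinates $(x,y)$ in which $\varphi_\ell$ has the form (2.3). Define $N_p$ by replacing $E_0$ with $E_{\zeta_j}$, and put
$$\varphi^p=\varphi_\ell-dx_a\wedge d\big(\xi_0(|y|)\,\tau_a^{\zeta_j}\big),\tag{4.1}$$
where $\xi_0=1$ on $[0,3]$ and $\xi_0=0$ on $[4,\infty)$. This is a closed $G_2$-structure, with metric $g^p$. For $|y|\le3$ it is the product structure on $T^3\times E_{\zeta_j}$. The construction is smooth in $p$ and equivariant under $\mathcal G$. Every $N_p$ is diffeomorphic to Joyce's manifold, which is simply connected with $b^2=12$ and $b^3=43$.

**Remark 4.2** (Periods). Let $N^{\rm out}$ be the complement of the tubes $\{|y|<2\}$. By the Gysin sequence, $H^3(T^7)^\Gamma$ injects into $H^3(N^{\rm out})$, with image the classes that vanish on the linking $\mathbb{RP}^3$'s. So a class on $N_p$ near $[\varphi^p]$ determines a vector $\ell$. Each tube is homotopy equivalent to $T^3\times S^2$, and integration over $S^2$ gives $\pm\zeta_j\in H^1(T^3)$. By Mayer–Vietoris these data, with orientations of the spheres, determine the class. For $[\varphi^p]$ they return $p$. They are unchanged by homotopies that respect the decomposition into tubes and $N^{\rm out}$.

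**Definition 4.3.** Near $L_j$ put $t_j=|\zeta_j|^{1/2}$ and
$$\varrho=\min\{1,|y|+t_j\},\qquad w=\min\{1,\varrho^{1/2}+(t_j/\varrho)^{1/2}\},$$
and put $\varrho=w=1$ elsewhere. Using the metric $g^p$, define
$$\|\chi\|_k=\sup|\chi|+\sum_{m=1}^k\sup w^{-1}\varrho^m|\nabla^m\chi|.$$
Let $\|T\|_w$ be the supremum over $q$ of $\varrho(q)/w(q)$ times the scale-invariant $C^{0,1/2}$-norm of $T$ on a ball about $q$ of radius comparable to $\varrho(q)$. For vector fields put $\|X\|_{\mathfrak X}=\|X\|_{C^1}+\|\nabla^2X\|_w$.

The weight is chosen so that $\int_{t_j}^1w\,d\varrho/\varrho\lesssim1$.

We say that compact torsion-free $G_2$-manifolds $(M_i,\varphi_i)$ *converge to* $(O,\varphi_0)$ if they converge in the Gromov–Hausdorff sense, and $\iota_i^*\varphi_i\to\varphi_0$ in $C^\infty_{\rm loc}(O\setminus L)$. Here the $\iota_i$ are embeddings of exhausting compact subsets of $O\setminus L$, compatible with the Gromov–Hausdorff approximations. The key a priori estimate is the following.

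**Proposition 4.4.** *Let $(M_i,\varphi_i)$ converge to $(O,\varphi_0)$. After passing to a subsequence, there are $p_i\to p_0$ and diffeomorphisms $\Psi_i:N_{p_i}\to M_i$, equal to $\iota_i$ on $N^{\rm out}$, such that*
$$[\Psi_i^*\varphi_i]=[\varphi^{p_i}]\qquad\text{and}\qquad\|\Psi_i^*\varphi_i-\varphi^{p_i}\|_k\to0\quad\text{for every }k.$$

Its proof is deferred to Section 5. In the rest of this section we deduce the main theorem from it.

### 4.2 The Laplacian on $N_p$

On a tube, write $X=X^h+X^v$ according to the splitting $T^3\times E_{\zeta_j}$. For $|y|\gg t_j$, parallel transport around the non-trivial loop in $\mathbb{RP}^3$ is close to $-1$ on vertical vectors. Therefore $|X^v|\lesssim\varrho\sup|\nabla X|$.

**Proposition 4.5.** *For $\delta$ small and $p\in P_\delta$, vector fields on $N_p$ satisfy $\|X\|_{\mathfrak X}\lesssim\|\Delta X\|_w$. In particular, $\Delta$ is invertible.*

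*Proof.* On a ball of radius comparable to $\varrho\gg t_j$, subtract from $X$ the affine field with the same $1$-jet at the centre. Constant horizontal fields are parallel, so this changes $\nabla^2X$ by $O(t_j^4\varrho^{-5}\|X\|_{C^1})$. Where $\varrho\lesssim t_j$, subtract only a constant horizontal field. The local Schauder estimates then give
$$\|X\|_{\mathfrak X}\lesssim\|\Delta X\|_w+\|X\|_{C^1}+\sup(\varrho/w)|\nabla^2X|.$$
Suppose that $p_i\to p_0$, $\|X_i\|_{\mathfrak X}=1$ and $\|\Delta X_i\|_w\to0$. We show that the right hand side tends to zero.

**Case 1: the regular part.** A limit of $X_i$ on $O\setminus L$ lifts to a bounded harmonic field on $T^7$. It is constant and $\Gamma$-invariant, so it is zero.

**Case 2: the neck.** Let $\varrho(q_i)\to0$ and $\varrho(q_i)/t_j\to\infty$. Rescale by $\varrho(q_i)$ and normalise $\nabla^2X_i$ by $(w/\varrho)(q_i)$. The limit has harmonic components and is $O(|y|^{-1/2}+|y|^{-3/2})$. It vanishes by Lemma 3.1(1).

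By these two cases, and by integrating $\nabla^2X_i$ inwards, both $(\varrho/w)|\nabla^2X_i|$ and $|\nabla X_i|$ tend to zero uniformly on $\{\varrho\ge Kt_j\}$, as first $i\to\infty$ and then $K\to\infty$.

**Case 3: the bubble.** Let $\varrho(q_i)\lesssim t_j$. Subtract a constant horizontal field and rescale. The limit is a harmonic field on $\mathbb R^3\times E_\zeta$ with $|\nabla^2X|\lesssim(1+|y|)^{-3/2}$. Its gradient tends to zero as $|y|\to\infty$, by the previous paragraph. So it is parallel by Lemma 3.2.

Hence $\|X_i\|_{C^1}$ and $\sup(\varrho/w)|\nabla^2X_i|$ tend to zero, a contradiction. ∎

### 4.3 The uniqueness theorem

**Lemma 4.6.** *Let $\delta,\epsilon$ be small, $p\in P_\delta$, and $\|\varphi-\varphi^p\|_2\le\epsilon$. Then $\varphi$ is isotopic to a $G_2$-structure $\varphi_1$, with metric $g_1$, such that the identity $(N_p,g_1)\to(N_p,g^p)$ is harmonic and*
$$|\varphi_1-\varphi^p|+\varrho|\nabla g_1|\lesssim\epsilon.$$

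*Proof.* Let $g$ be the metric of $\varphi$. We seek a harmonic map $f=\exp^{g^p}X:(N_p,g)\to(N_p,g^p)$. Its tension field has the form $\mathcal T_0+\Delta X+\mathcal N(X)$, with $\|\mathcal T_0\|_w\lesssim\epsilon$.

On the tubes the target is a product, so $f=(x+X^h,\exp X^v)$. Thus $X^h$ enters only through its derivatives, and all curvature terms involve only $X^v$. We have $|X^v|\lesssim\varrho\|X\|_{\mathfrak X}$ and $\varrho^{k+1}|\nabla^k\mathrm{Rm}|\lesssim w/\varrho$. The part of the linear curvature term that does not involve $g-g^p$ is $\mathrm{Ric}(g^p)X$. It is supported in $3\le|y|\le4$, and its coefficient is $O(\delta^2)$. The remaining terms are products involving $g-g^p$, or are at least quadratic in $X$.

Consequently $\mathcal N(0)=0$, and on the ball $\|X\|_{\mathfrak X}\le s$ the map $\mathcal N$ has Lipschitz constant $O(\epsilon+\delta^2+s)$ with respect to $\|\cdot\|_w$. Proposition 4.5 and the contraction principle give a solution with $\|X\|_{\mathfrak X}\lesssim\epsilon$. The maps $\exp(sX)$, $0\le s\le1$, are diffeomorphisms which change $\varrho$ by a bounded factor. Take $\varphi_1=f_*\varphi$. ∎

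**Proposition 4.7.** *There is $\epsilon>0$ such that, for $\delta$ small and $p\in P_\delta$, any two torsion-free $G_2$-structures $\varphi\in[\varphi^p]$ with $\|\varphi-\varphi^p\|_2\le\epsilon$ are isotopic.*

*Proof.* Put both in the gauge of Lemma 4.6, and call them $\varphi_1$ and $\varphi_2=\varphi_1+\chi$. We use $g_1$ for norms and derivatives, and write $\|\cdot\|$ for the $L^2$-norm. By Lemma 2.6, $\chi=\mathcal L_X\varphi_1+\chi'$.

The form $\Theta(\varphi_2)-\Theta(\varphi_1)$ is closed. By (2.4) it equals $\mathcal L_X(*\varphi_1)-*\chi'+O(|\chi|^2)$. Wedge with the exact form $\chi'$ and integrate. The Lie derivative contributes zero, so
$$\|\chi'\|\lesssim\epsilon\|\chi\|.$$

Next, let $D=\mathrm{vol}_{g_2}/\mathrm{vol}_{g_1}$. Subtracting the two harmonic map equations gives $\operatorname{div}(Dg_2^{-1})=O(\epsilon|\chi|/\varrho)$. Moreover,
$$Dg_2^{-1}=g_1^{-1}-\big(\mathcal L_Xg_1-(\operatorname{div}X)g_1\big)+O(|\chi'|+|\chi|^2).$$
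Since $g_1$ is Ricci-flat, $\int\langle\mathcal L_Xg_1-(\operatorname{div}X)g_1,\nabla X\rangle=\|\nabla X\|^2$. Pairing the divergence equation with $X$ therefore gives
$$\|\nabla X\|^2\lesssim\epsilon\|\chi\|\big(\|\nabla X\|+\|X/\varrho\|\big).$$

We have $\|X/\varrho\|\lesssim\|\nabla X\|$ uniformly in $p$. This follows from Hardy's inequality on the four-dimensional fibres $E_{\zeta_j}$, and from the Poincaré inequality on $N^{\rm out}$, whose flat metric has no parallel vector field.

Hence $\|\chi\|\lesssim\|\nabla X\|+\|\chi'\|\lesssim\epsilon\|\chi\|$, and $\chi=0$ for $\epsilon$ small. ∎

### 4.4 The existence and classification theorem

Fix $\epsilon$ as in Proposition 4.7. Call $p$ *solvable* if $[\varphi^p]$ contains a torsion-free $\varphi$ with $\|\varphi-\varphi^p\|_2<\epsilon$.

**Lemma 4.8.** *For every $k$ and $\epsilon_1>0$ there is $\delta$ such that, for solvable $p\in P_\delta$, one can choose $\varphi$ with $\|\varphi-\varphi^p\|_k<\epsilon_1$.*

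*Proof.* Let $p_i\to p_0$ be solvable, with solutions $\varphi_i$. A subsequence converges in $C^1_{\rm loc}(O\setminus L)$ to a torsion-free structure $\varphi_\infty$ with $|\nabla\varphi_\infty|\lesssim|y|^{-1/2}$. Its lift to $T^7$ is therefore Hölder continuous.

Let $z:T^7\to T^7$ be the map which is harmonic for this metric and differs from the identity by a function of mean zero. It is $\Gamma$-equivariant, and it is $C^1$ by the Schauder estimates. Off the singular set, $\Delta|dz|^2=2|\nabla dz|^2$. That set has codimension four, so integration against cut-off functions gives $\nabla dz=0$. Thus $z$ is a diffeomorphism and $z_*\varphi_\infty$ is constant. Its periods are those of $\varphi_0$, so $z_*\varphi_\infty=\varphi_0$.

The metrics of $\varphi_i$ are uniformly equivalent to $g^{p_i}$. It follows that $(N_{p_i},\varphi_i)$ converges to $(O,\varphi_0)$, with embeddings close to $z^{-1}$. Apply Proposition 4.4. The map $z$ is equivariantly homotopic to the identity, so by Remark 4.2 the parameter obtained there is $p_i$ itself. ∎

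**Theorem 4.9.** *There are $\delta,\epsilon'>0$ such that the following hold.*

1. *Every $p\in P_\delta$ is solvable, and the solution $\tilde\varphi^p$ is unique up to isotopy. It can be chosen so that $\|\tilde\varphi^p-\varphi^p\|_k\to0$ as $p\to p_0$, for every $k$.*
2. *Every compact torsion-free $G_2$-manifold $(M,\varphi)$ with $d_{GH}(M,O)<\epsilon'$ is isomorphic to $(N_p,\tilde\varphi^p)$ for some $p\in P_\delta$. In particular, it has holonomy $G_2$.*
3. *For $p,p'\in P_\delta$, the $G_2$-manifolds $(N_p,\tilde\varphi^p)$ and $(N_{p'},\tilde\varphi^{p'})$ are isomorphic if and only if $p'\in\mathcal Gp$.*

*Proof.* 1. Choose $\delta$ so that Lemma 4.8 holds with $k=3$ and $\epsilon_1=\epsilon/2$. Joyce's metrics [Joy00, §12.2] converge to $O$, so Proposition 4.4 shows that $P_\delta$ contains a solvable parameter. The solvable set is open by Theorem 2.5.

It is also closed. Indeed, if $p_n\to p\in P_\delta$, the solutions given by Lemma 4.8 subconverge in $C^{2,\alpha}$ to a torsion-free $\varphi\in[\varphi^p]$ with $\|\varphi-\varphi^p\|_2\le\epsilon/2$. By [DK81], it becomes smooth after pulling back by a diffeomorphism arbitrarily $C^3$-close to the identity.

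Since $P_\delta$ is connected, every $p$ is solvable. The remaining claims are Proposition 4.7 and Lemma 4.8.

2. Otherwise there are counterexamples $(M_i,\varphi_i)$ with $d_{GH}(M_i,O)\to0$. A subsequence converges to $(O,\varphi')$, where $\varphi'$ is a constant $\Gamma$-invariant $G_2$-form inducing the given metric. There are sixteen such forms. They are permuted transitively by the coordinate reflections, which commute with $\Gamma$, so we may take $\varphi'=\varphi_0$. Propositions 4.4 and 4.7 now give a contradiction. The holonomy is $G_2$ because $N_p$ is simply connected.

3. If $p'\in\mathcal Gp$, the manifolds are isomorphic by equivariance and uniqueness. Conversely, let $p_i,p_i'\to p_0$, and let $F_i$ be isomorphisms between the corresponding manifolds. A subsequence converges to some $F\in\mathcal G$. Comparing periods as in Remark 4.2 gives $p_i'=Fp_i$ for large $i$. The claim follows after decreasing $\delta$ and $\epsilon'$. ∎

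## 5 Proof of Proposition 4.4

We work near one singular torus $T^3$ and drop the index $i$. The symbol $o(1)$ refers to $i\to\infty$.

In Sections 5.1 and 5.2 we define the size $S$ of the largest bubble and construct coordinates at distance $\gg S$ from the singular torus. In Section 5.3 we show that the geometry at scale $S$ is a product. In Sections 5.4 and 5.5 we show that the bubble is almost the same over all points of $T^3$. Section 5.6 constructs the diffeomorphism.

### 5.1 The neck region

Let $U\subset M$ be the region bounded by $\iota(\{|y|=2\})$. Let $\mathfrak d(q,R)$ be the infimum, over all unit balls in $\mathcal C$, of the pointed Gromov–Hausdorff distance to the rescaled ball $R^{-1}B(q,R)$. For a small $\epsilon_0>0$, to be fixed in Lemma 5.2, put
$$S=\sup\{R\le10^3:\ \mathfrak d(q,R)\ge\epsilon_0\text{ for some }q\in U\}.$$
Then $S\to0$.

Let $r(q)$ be the largest radius at which the ball about $q$ has at least $3/4$ of the Euclidean volume, multiplied by the constant which makes $r=|y|$ on $\mathcal C$. By Section 2.3, for $\epsilon_0$ small we have:

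**(5.1)** If $q\in U$ and $\max\{S,r(q)\}\le R\le10$, then $R^{-1}B(q,100R)$ is as close as we wish to a ball in $\mathcal C$. The approximation is smooth where $|y|\ge1/100$, and $r/R$ is close to $|y|$ on $R^{-1}B(q,10R)$.

The supremum defining $S$ is positive. Otherwise (5.1), applied where $r$ is almost minimal, would give a point with much smaller $r$.

On the *neck* $\{r\ge S\}\cap U$ we smooth $r$ by patching the local functions $|y|$. Then $|\nabla r|$ is close to $1$, so the neck is diffeomorphic to $T^3\times\mathbb{RP}^3\times[0,1]$. It has a double cover which unwraps $\mathbb{RP}^3$. We call $\{r\le S\}$ the *core*.

**Lemma 5.2.** *Put $v=r^{-1/4}+S^{11/4}r^{-19/4}$. If $\epsilon_0$ is small, then the following holds on $\{3S\le r\le1\}$ for large $i$. We have $|\mathrm{Rm}|\lesssim v$. Moreover $|\nabla^3f|\lesssim v$ for every harmonic function $f$ on the double cover with $|\nabla f|\le1$ on $\{2S\le r\le3/2\}$. Each further derivative costs a factor $r^{-1}$.*

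*Proof.* Let $W$ be first $\mathrm{Rm}$ and then $\nabla^3f$. If the claim fails, there is a sequence with $\epsilon_0\to0$ along which $\max|W|/v\to\infty$. Let the maximum be attained at $q$. A priori $|W|\lesssim r^{-2}$, so $r(q)/S\to\infty$ and $r(q)\to0$.

After rescaling by $r(q)$, the manifolds converge to $\mathcal C$. The tensors $W/|W(q)|$ converge to a non-zero harmonic tensor which is $O(|y|^{-1/4}+|y|^{-19/4})$. For $W=\mathrm{Rm}$ the limit is of type (B) in Lemma 3.1. For $W=\nabla^3f$, the terms that arise from commuting derivatives are $O(v)$ in the scale-invariant sense, by the curvature bound. They disappear in the limit, which is of type (A). Both cases contradict Lemma 3.1. Higher derivatives are bounded by elliptic regularity. ∎

### 5.2 Harmonic coordinates

Averaging the Gromov–Hausdorff approximations at a fixed scale gives uniformly Lipschitz maps $U\to T^3$ which equal $x$ on $\partial U$. Let $u:U\to T^3$ be the harmonic map in this relative homotopy class. It differs from the given map by a bounded function, by Moser iteration. So $|\nabla u|\lesssim1$ on $\{r\le3/2\}$, including the core.

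From now on, $y$ denotes the odd harmonic $\mathbb R^4$-valued function on the double cover of the neck which equals the orbifold coordinate on $\partial U$ and vanishes on $\{r=S\}$. It is bounded by the maximum principle. Bounded harmonic functions extend across the singular set, so $z=(u,y)$ converges smoothly to the orbifold coordinates away from it.

We claim that $b=\sup_{2S\le r\le3/2}|\nabla y|$ is bounded. Integrating Lemma 5.2 twice, inwards from a fixed radius $r_1$, gives
$$|\nabla y|\lesssim C(r_1)+b\,(r_1^{7/4}+K^{-11/4})\qquad\text{for }r\ge KS/2.$$
Since $y$ is odd, $|y|$ is at most $CKS$ times this quantity on $\{r=KS\}$. By the maximum principle the same holds on $\{S\le r\le KS\}$. Interior estimates then give
$$b\lesssim KC(r_1)+b\,(Kr_1^{7/4}+K^{-7/4}).$$
Choosing first $K$ large and then $r_1$ small proves the claim.

Now integrate Lemma 5.2 inwards from an arbitrarily small fixed radius, at which $\nabla^2z\to0$. On $\{3S\le r\le1\}$ we obtain
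$$r^k|\nabla^{k+2}z|\le o(1)+C_kS^{11/4}r^{-15/4},\tag{5.3}$$
$$|\varphi-z^*\varphi_0|\le o(1)+C(S/r)^{11/4}.\tag{5.4}$$

Fix $K_0$ large. For $r\ge K_0S/2$ the map $z$ is a local diffeomorphism, and $|y|/r$ is close to $1$ by oddness and (5.1). Hence $z$ is a covering over $T^3\times\{K_0S\le|y|\le1\}/\pm1$. It has one sheet where $r$ is close to $1$, so it is a coordinate system.

Let $q_x$ be the point with coordinates $(x,(K_0S,0,0,0))$. By (5.1), every point with $r\lesssim S$ is within $O(S)$ of the coordinate region. Since $u$ is Lipschitz, for $R,\rho\ge S$ we get
$$d(q,q_x)\lesssim|u(q)-x|+r(q)+S,\qquad\operatorname{Vol}\{|u-x|\le R,\ r\le\rho\}\lesssim R^3\rho^4.\tag{5.5}$$

Let $A^{ab}(x)$ be the value of $\langle du_a,du_b\rangle$ at the point with coordinates $(x,(S^{1/2},0,0,0))$. By (5.3) and (5.4), $A\to\mathrm{Id}$ in $C^1(T^3)$.

### 5.3 The Hessian estimate

In this section and the next we fix $x_0\in T^3$ and rescale so that the length $S$ becomes $1$. We keep the symbol $S$ for the original number. Put
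$$\Lambda=S^{-1/6},\qquad\mathsf L=\log(1/S),\qquad\varrho=1+r.$$
Translate $u$ so that $x_0=0$. Make constant linear changes of $u$ and of $y$, so that each has orthonormal differentials at the point used to define $A(x_0)$. Define
$$X_a=\nabla u_a,\quad H_a=\nabla^2u_a,\quad Q^{ab}=\langle X_a,X_b\rangle-\delta_{ab},\quad Y_c=X_a\times X_b-X_c,$$
where $(a,b,c)$ is cyclic in the last formula, and put $\mathfrak q=|Q|+|Y|$. Let $V$ be the vector field $\frac12\nabla|y|^2$, cut off to zero for $r\le3$, and put $B=\nabla V-g+X_a\otimes X_a$.

On $B(q_0,100\Lambda)$ we have
$$\mathfrak q+|B|\lesssim\varrho^{-11/4},\qquad|\langle V,X_a\rangle|\lesssim\varrho^{-7/4},\qquad|\nabla^kH|\lesssim\varrho^{-15/4-k}\ \text{ for }r\ge3.\tag{5.6}$$
The last bound is (5.3), because $S\le\Lambda^{-15/4}$. Integrating (5.3) out to the normalisation point bounds the Gram matrices of $u$ and of $y$, because $S^{1/2}\le\Lambda^{-11/4}$. The functions $\langle X_a,\nabla y\rangle$ and $\langle X_a\times X_b,\nabla y\rangle$ are odd, so they are bounded by $Cr$ times their gradients. This gives the other bounds in (5.6).

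Let $\xi$ be a cut-off function at scale $\Lambda$, equal to $1$ on the core and for $|y|\le\Lambda$, and to $0$ for $|y|\ge2\Lambda$. Put
$$m(R)=\int_{B(q_0,R)}|H|^2,\qquad J(R)=\int_{|u|\le R}\xi\,\mathfrak q\,\varrho^{-11/4}.$$

**Proposition 5.7.** *For $1\le R\le CS^{-1/100}$ we have $m(R)\lesssim R/\mathsf L$ and $J(R)\lesssim R^{9/4}$.*

The proof uses only (5.5) and (5.6). So the same bounds hold when the centre is moved by $O(S^{-1/100})$.

*Proof.* Since $u$ is harmonic, $\varphi$ is parallel and $\mathrm{Ric}=0$,
$$\Delta Q^{ab}=2\langle H_a,H_b\rangle,\qquad|\Delta Y|\lesssim|H|^2,\qquad\operatorname{div}H_a=0,\qquad\operatorname{div}Y_c=0.$$
The last identity holds because $du_a\wedge du_b\wedge*\varphi$ is closed. We also have
$$\langle Y_c,X_d\rangle=\delta_{cd}\big(\varphi(X_1,X_2,X_3)-1\big)-Q^{cd}=\tfrac12\delta_{cd}\operatorname{tr}Q-Q^{cd}+O(\mathfrak q^2).$$
The second equality follows by expanding $|X_3+Y_3|^2=|X_1|^2|X_2|^2-\langle X_1,X_2\rangle^2$.

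**Step 1: first bounds.** Integrating $\Delta\operatorname{tr}Q=2|H|^2$ against a cut-off function gives $m(D)\lesssim D^{-2}\int_{B(q_0,2D)}|Q|\lesssim D^{9/4}$ for $1\le D\le10\Lambda$.

Apply (2.7) to $\mathfrak q$ on balls of radius $\Lambda$, and integrate the result against $\xi\varrho^{-11/4}$ over $\{|u|\le R\}$. This produces the kernel
$$\int_{|u|\le R}\xi\,d(q,\cdot)^{-5}\varrho^{-11/4}\lesssim\big(1+d(q,q_0)/R\big)^{-11/4}.$$
To check this bound, note first that the integral is $O(1)$, because $\varrho^{-11/4}$ has integral $O(D^{17/4})$ over any ball of radius $D\ge1$. If $D=d(q,q_0)\gg R$, then the part where $\varrho\gtrsim D$ contributes $O(R^2D^{-11/4})$. The rest lies at distance $\gtrsim D$ from $q$ and contributes $O(R^3D^{-15/4})$. Hence, for $1\le R\le\Lambda^{1/4}$,
$$J(R)\lesssim R^3\Lambda^{-3/2}+\sum_{D=2^jR\le10\Lambda}(R/D)^{11/4}m(D)\lesssim R^{9/4}.\tag{5.8}$$

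**Step 2: three identities.** Let $1\le R\le\Lambda^{1/4}$, and let $\sigma\in C_c^\infty(B_R)$ satisfy $|\partial^k\sigma|\lesssim R^{-k}$. We regard $\sigma$ and its derivatives $\sigma_a,\sigma_{ab},\dots$ as functions on $M$ through $u$. Write $\doteq$ for equality up to $O(\mathfrak e)$, where
$$\mathfrak e(R)=R^{-2}J(R)+R^3\Lambda^{-3/4}.$$

In the integrations by parts below, each term containing $\nabla\xi$ has the form $\int(\partial^k\sigma)F$. Here $F$ is supported where $r\sim\Lambda$, and $|\nabla^nF|\lesssim\Lambda^{-19/4+k-n}$. Move the $k$ derivatives onto $F$ in the coordinates $(u,y)$. This shows that such a term is $O(R^3\Lambda^{-3/4})$. Also $\int_{|u|\le R}\xi\mathfrak q^2\lesssim J(R)$.

Testing the equation for $\Delta Q^{cd}$ against $\xi\sigma$, and $\operatorname{div}Y_c=0$ against $\xi\sigma_e$, gives
$$2\int\xi\sigma\langle H_c,H_d\rangle\doteq\int\xi\sigma_{aa}Q^{cd},\tag{5.9}$$
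$$\int\xi\sigma_{de}Q^{cd}\doteq\frac12\int\xi\sigma_{ce}\operatorname{tr}Q.\tag{5.10}$$

Next, integrate the divergence of $\xi\sigma_aH_a(V,\cdot)$. We use $2\sigma_{ab}H_a(X_b,V)=\sigma_{ab}V(Q^{ab})$ and $\operatorname{div}V=4+O(\varrho^{-11/4})$, and obtain
$$\int\xi\sigma_a\langle H_a,\nabla V\rangle\doteq-\frac12\int\xi\sigma_{ab}V(Q^{ab})\doteq2\int\xi\sigma_{ab}Q^{ab}+\frac12\int\xi\sigma_{abc}\langle V,X_c\rangle Q^{ab}.$$
The last term is $O(1)$ by (5.5) and (5.6). By (5.10) and (5.9), the term before it is $\doteq2\int\xi\sigma|H|^2$.

On the left, $\langle H_a,\nabla V\rangle=\langle H_a,B\rangle-H_a(X_c,X_c)$, and $H_a(X_c,X_c)=X_c(Q^{ac})-\frac12X_a(\operatorname{tr}Q)$. Integration by parts and (5.10) give $\int\xi\sigma_aH_a(X_c,X_c)\doteq0$. Therefore
$$2\int\xi\sigma|H|^2=\int\xi\sigma_a\langle H_a,B\rangle+O(\mathfrak e+1).\tag{5.11}$$

**Step 3: a Riccati inequality.** Let $\eta$ be smooth and non-increasing, equal to $1$ on $[0,\frac12]$, and supported in $[0,1)$. Put $H_\nu=u_aH_a/|u|$ and
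$$\theta(R)=\frac1R\int\xi\,\eta\Big(\frac{|u|}R\Big)|H|^2,\qquad\theta_{\rm rad}(R)=-\frac1{R^2}\int\xi\,|u|\,\eta'\Big(\frac{|u|}R\Big)|H_\nu|^2\ \ge0.$$
Let $\mathsf v_c=x_c\,\eta(|x|/R)$. Apply (5.10) to $\sigma=\partial_e\mathsf v_c$, sum over $c$ and $e$, and use (5.9). This gives
$$\int\xi\big(|H|^2\partial_c\mathsf v_c-2\langle H_c,H_d\rangle\partial_d\mathsf v_c\big)\doteq0,$$
which is the monotonicity formula
$$R\theta'=2\theta_{\rm rad}+O(\mathfrak e/R).\tag{5.12}$$

Now take $\sigma=\eta(|x|/R)$ in (5.11). Since $\int_{|u|\le R}\xi|B|^2\lesssim R^3$, the Cauchy–Schwarz inequality gives
$$\theta\lesssim\theta_{\rm rad}^{1/2}+(\mathfrak e+1)/R.\tag{5.13}$$

By (5.8), $\mathfrak e\lesssim R^{1/4}$. Hence $\theta^2\le C_1(R\theta'+R^{-3/4})$ on $[1,\Lambda^{1/4}]$. If $\theta^2\ge2C_1R^{-3/4}$ at some radius, then $R\theta'\ge\theta^2/2C_1$ from that radius on. Since $\theta$ stays finite up to $\Lambda^{1/4}$, it follows that
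$$\theta(R)\lesssim R^{-3/8}+1/\log(\Lambda^{1/4}/R).$$
In particular $\theta\lesssim1/\mathsf L$ on $[\Lambda^{1/80},\Lambda^{1/8}]$.

**Step 4: small radii.** For a large constant $K$, let $\theta^*$ be the maximum of $\theta$ on $[K,\Lambda^{1/8}]$. Let $K\le R\le\Lambda^{1/80}$. In (5.8), use $m(D)\lesssim D\theta^*$ for $D\le\Lambda^{1/8}/C$, and $m(D)\lesssim D^{9/4}$ for larger $D$. This gives $J(R)\lesssim R\theta^*+\Lambda^{-1/40}$. By (5.12),
$$-R\theta'\lesssim R^{-2}\theta^*+R^{-1}\Lambda^{-1/40}.$$
Integrating up to $\Lambda^{1/80}$ yields $\theta^*\lesssim1/\mathsf L+K^{-2}\theta^*$. For $K$ large we conclude that $\theta^*\lesssim1/\mathsf L$. This proves the proposition. ∎

### 5.4 The periods at small scales

Take any sequence of base points $x_0$, and a pointed limit of the rescaled manifolds at $q_{x_0}$. By Proposition 5.7 it splits as $\mathbb R^3\times Z$, with $u$ converging to the projection. The fields $Y_c$ become parallel and decay, so they vanish. Hence $\varphi$ converges to a structure of the form (2.3). By (5.3) and (5.4), $y$ gives a chart at infinity on $Z$.

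The singular points of $Z$ are isolated, and their tangent cones are non-trivial quotients of $\mathbb R^4$. If there is one, then $Z=E_0$ by the rigidity in Bishop–Gromov. Otherwise Theorem 2.2 applies. So $Z=E_\zeta$ for some $\zeta\in\mathbb R^3/\pm1$, and $|\zeta|\lesssim1$ by the definition of $S$.

If $\zeta\ne0$, the convergence is smooth. By the implicit function theorem, the fibres $u^{-1}(x)$ then contain unique minimal spheres $\Sigma_x$ near the bolt. A diagonal argument gives open subsets of $T^3$ over which the $\Sigma_x$ form a smooth family, and which eventually contain $x_0$ whenever $\zeta\neq0$. Integrating over these spheres, define
$$\lambda=\int_\Sigma\varphi,\qquad\mu=\int_\Sigma*\varphi.$$
These are a closed $1$-form and a closed $2$-form, defined up to a common sign. We set them to zero elsewhere. We can arrange that $\pm\lambda(x_0)\to\pm\zeta$ along every sequence as above, including when $\zeta=0$. In the original units, $\lambda$ and $\mu$ are $S^{-2}$ times the fibre integrals.

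For a large fixed $C$, put
$$h(x)=\|H\|_{L^2(B(q_x,C))},\qquad k(x)=\int_{B(q_x,C)}\mathfrak q.$$
By Proposition 5.7, on balls $B_R\subset\mathbb R^3$ in the range considered there,
$$\int_{B_R}h^2\lesssim R/\mathsf L,\qquad R^{-3}\int_{B_R}(h+k)\lesssim R^{-3/4}.\tag{5.14}$$
In what follows $\tau>0$ is fixed, and constants may depend on it.

**Lemma 5.15.** *Where $|\lambda|\ge\tau/4$, we have $|\nabla\lambda|\lesssim h$ and $|\mu-*\lambda|\lesssim h+k$.*

*Proof.* Near such a fibre the geometry is bounded. The equation $\Delta H=\mathrm{Rm}*H$ shows that $H$ and its derivatives are $O(h)$ there. It follows that $\mathfrak q\lesssim h+k$.

Identify nearby fibres using the orthogonal lifts of the fields $\partial_{x_a}$. The fibre metrics then vary at rate $O(h)$ in every $C^n$. The bolt has no Jacobi fields, so $\Sigma_x$ also moves at rate $O(h)$. Hence there are lifts $\tilde X_a$ tangent to the family of spheres with $\tilde X_a=X_a+O(h+k)$ and $\nabla\tilde X_a=O(h)$. This gives
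$$\partial_b\lambda_a=\int_\Sigma\tilde X_a\lrcorner\,\mathcal L_{\tilde X_b}\varphi=O(h).$$

The frame $(X_a)$ is within $O(\mathfrak q)$ of an orthonormal associative frame. For such a frame, (2.3) shows that $*\varphi(X_a,X_b,\cdot,\cdot)=\varphi(X_c,\cdot,\cdot)$ on the orthogonal complement, for $(a,b,c)$ cyclic. This gives the second estimate. ∎

**Lemma 5.16.** *Let $R_*=S^{-1/100}$. If $|\lambda(0)|\ge4\tau$, then $\pm\lambda=\pm\lambda(0)+o(1)$ on $B_{R_*}$.*

*Proof.* Put $\mathsf c=\lambda(0)$ and $\mathsf d=\min\{|\lambda-\mathsf c|,|\lambda+\mathsf c|,3\tau\}$. Then $\mathsf d$ is Lipschitz, with $|\nabla\mathsf d|\lesssim h$. Where $\mathsf d<3\tau$, choose the sign of $(\lambda,\mu)$ for which $\lambda$ is near $\mathsf c$. Let $\xi_1$ be a cut-off function equal to $1$ on $[0,\tau]$ and to $0$ on $[2\tau,\infty)$. The forms
$$\lambda'=\mathsf c+\xi_1(\mathsf d)(\lambda-\mathsf c),\qquad\mu'=*\mathsf c+\xi_1(\mathsf d)(\mu-*\mathsf c)$$
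are single-valued and defined everywhere. They satisfy
$$|\nabla\lambda'|\lesssim h,\qquad|d\lambda'|+|d\mu'|\lesssim h\,\mathbf 1_{\{\mathsf d\ge\tau\}},\qquad|\mu'-*\lambda'|\lesssim h+k.$$

Fix a centre $x$. Let $\mathsf d_R$ be the mean of $\mathsf d$ on $B_R(x)$. Let $\lambda'_R$ be the value at $x$ of the convolution of $\lambda'$ with a radial mollifier supported in $B_R$. By the Poincaré inequality and (5.14), $|\mathsf d_R-\mathsf d_{R/2}|\lesssim\mathsf L^{-1/2}$.

Suppose that $\mathsf d_R\le\tau/2$. The embedding $W^{1,2}\subset L^6$ shows that $\{\mathsf d\ge\tau\}\cap B_R(x)$ has measure $O(R^3\mathsf L^{-3})$. Since $\mathsf d=|\lambda'-\mathsf c|$ outside this set, we get
$$\big|\mathsf d_R-|\lambda'_R-\mathsf c|\big|\lesssim\mathsf L^{-1/2},\qquad\int_{B_R(x)}h\,\mathbf 1_{\{\mathsf d\ge\tau\}}\lesssim R^2\mathsf L^{-2}.$$
The difference of the mollifiers at radii $R$ and $R/2$ is $\Delta G$, for a function $G$ supported in $B_R$ with $|\nabla^nG|\lesssim R^{-1-n}$. Write $-\Delta=d^*d+dd^*$ and $*\lambda'=\mu'+O(h+k)$, and integrate by parts. This gives
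$$|\lambda'_R-\lambda'_{R/2}|\lesssim\mathsf L^{-2}+R^{-3/4}.$$

There are $O(\mathsf L)$ dyadic radii between $K$ and $2R_*$, so these errors sum to $O(\mathsf L^{-1}+K^{-3/4})$. Let $K\to\infty$ slowly. By induction over the radii, in either direction, if $\mathsf d_R=o(1)$ for one radius in this range then the same holds for all of them. Also, $\mathsf d$ varies by $o(1)$ on $B_K(x)$, because $h\lesssim\mathsf L^{-1/2}$.

Start at the centre $0$, where $\mathsf d=0$, and go up to radius $2R_*$. This shows that $\mathsf d_{R_*}=o(1)$ for every centre $x\in B_{R_*}$. Going down at $x$ gives $\mathsf d(x)=o(1)$. ∎

### 5.5 The periods at all scales

We return to the original units and coordinates on $T^3$. The tensor $T=\lambda\otimes\lambda$ is single-valued and bounded. Say that $\mathcal P(\gamma)$ holds if the oscillation of $T$ on balls of radius $S^\gamma$ tends to zero uniformly. Lemma 5.16, applied for every $\tau$, gives $\mathcal P(\gamma_0)$ for $\gamma_0=1-1/200$.

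Put $\mathsf A=A/\sqrt{\det A}$ and $\kappa=1/300$. On a ball of radius $S^{\gamma_0}$ where $|\lambda|\ge\tau/4$, Lemma 5.15 and (5.14) show that the equations $d\lambda=d\mu=0$ take the form
$$d\lambda=0,\qquad\partial_a(\mathsf A^{ab}\lambda_b+\mathsf E^a)=0,\qquad\text{where the mean of }|\mathsf E|\text{ is }O(S^\kappa).\tag{5.17}$$

**Proposition 5.18.** *After passing to a subsequence, $\pm\lambda$ converges uniformly on $T^3$ to a non-zero constant.*

*Proof.* Assume $\mathcal P(\gamma)$ for some $0<\gamma\le\gamma_0$. Rescale $T^3$ about arbitrary points so that the length $R=\min\{1,S^{\gamma-\kappa/2}\}$ becomes $1$. We show that $T$ then subconverges locally uniformly.

**Step 1: mollification.** Near points with $|\lambda|\ge\tau/2$, let $\bar\lambda$ be the mollification of $\lambda$ at the original scale $S^\gamma/2$. By $\mathcal P(\gamma)$, it is well defined up to sign, and $\bar\lambda=\lambda+o(1)$. It satisfies the equations in (5.17) with an error $\bar{\mathsf E}$ such that, after rescaling,
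$$|\nabla\bar{\mathsf E}|\lesssim RS^{\kappa-\gamma}+\sup|\nabla\mathsf A|=o(1).$$
Let $\mathcal L=\partial_a\mathsf A^{ab}\partial_b$. Differentiating the equation gives $\mathcal L\bar\lambda_c=\partial_aF^a_c$, with $F\to0$ uniformly. The matrix $\mathsf P=\nabla\bar\lambda$ is symmetric, and $|\operatorname{tr}\mathsf P|\le o(1)(1+|\mathsf P|)$.

**Step 2: subsolutions.** For $\mathsf e\in\mathbb R^3$ with $|\mathsf e|\le1$, put
$$\Phi_{\mathsf e}(\mathsf v)=|\mathsf v|^2-\tfrac54(\mathsf v\cdot\mathsf e)^2.$$
A symmetric trace-free $3\times3$ matrix satisfies $|\mathsf P\mathsf e|^2\le\frac23|\mathsf P|^2$. Hence $\operatorname{tr}(\Phi_{\mathsf e}''\mathsf P^2)\ge\frac13|\mathsf P|^2$ for such matrices.

We modify $\Phi_{\mathsf e}$ so that it is constant near $0$. Let $\beta$ be smooth and convex, constant on $(-\infty,11\tau^2]$, and the identity on $[13\tau^2,\infty)$. Define
$$\tilde\Phi=\beta\big(\Phi_{\mathsf e}+10\tau|\mathsf v|\big)\ \text{ for }|\mathsf v|\le2\tau,\qquad\tilde\Phi=\Phi_{\mathsf e}+10\tau|\mathsf v|\ \text{ for }|\mathsf v|\ge2\tau.$$
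This function is smooth, even, and constant for $|\mathsf v|\le\tau$. It equals $\Phi_{\mathsf e}+O(\tau)$ on bounded sets. Its Hessian is the sum of a bounded positive semi-definite matrix and a multiple of $\Phi''_{\mathsf e}$ with coefficient in $[0,1]$.

Therefore $\tilde\Phi(\bar\lambda)$ extends by a constant to a smooth function defined everywhere. It satisfies
$$\mathcal L\tilde\Phi(\bar\lambda)=\partial_a(\tilde\Phi_cF^a_c)+\tilde\Phi_{cd}\big(\mathsf A^{ab}\mathsf P_{ac}\mathsf P_{bd}-F^a_c\mathsf P_{ad}\big)\ \ge\ \partial_a(\tilde\Phi_cF_c^a)-o(1).$$
By [GT01, Thm. 8.16], on any ball it differs by $o(1)$ from a bounded subsolution of $\mathcal L$. Such subsolutions are precompact in $L^2_{\rm loc}$, and they satisfy the local maximum estimate [GT01, Thm. 8.17].

**Step 3: convergence.** Let $\tau\to0$. The $\Phi_{\mathsf e}$ span all quadratic forms, and we regard them as linear functions of $T$. So $T$ subconverges in $L^2_{\rm loc}$ to some $T_\infty$, and every $\Phi_{\mathsf e}(T_\infty)$ is subharmonic.

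A bounded subharmonic function has a Lebesgue value at every point. Since $T_\infty$ has the form $\mathsf v\otimes\mathsf v$ almost everywhere, its Lebesgue value at any point $x$ has the form $\mathsf c\otimes\mathsf c$.

Let $x_i\to x$, and let $\pm\mathsf v$ be a limit point of $\lambda(x_i)$. The local maximum estimate gives $\Phi_{\mathsf e}(\mathsf v)\le\Phi_{\mathsf e}(\mathsf c)$ for all $\mathsf e$. Taking $\mathsf e=0$ gives $|\mathsf v|\le|\mathsf c|$. If $\mathsf c\ne0$, then $\mathsf e=\mathsf c/|\mathsf c|$ gives
$$-\tfrac14|\mathsf v|^2\le\Phi_{\mathsf e}(\mathsf v)\le-\tfrac14|\mathsf c|^2.$$
So $\mathsf v=\pm\mathsf c$ in either case. Hence $T_\infty$ is continuous and the convergence is locally uniform.

**Step 4: iteration.** Step 3 implies $\mathcal P(\gamma')$ for every $\gamma'>\max\{0,\gamma-\kappa/2\}$. After finitely many repetitions we reach $R=1$. Then the functions $\Phi_{\mathsf e}(T_\infty)$ are subharmonic on $T^3$, so $T_\infty$ is constant.

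It remains to see that this constant is not zero. By the definition of $S$, there are balls of radius $(1+o(1))S$ with $\mathfrak d\ge\epsilon_0$. Their centres have $r\lesssim S$, since otherwise they would become flat by Lemma 5.2. The rescaled limit at these centres is not $\mathcal C$, so it has $\zeta\ne0$. ∎

### 5.6 Proof of Proposition 4.4

By Proposition 5.18, the spheres $\Sigma_x$ are defined over all of $T^3$. We can orient them so that $\lambda\to\mathsf c\neq0$. Every rescaled limit along the core is $\mathbb R^3\times E_{\mathsf c}$.

For the torus $L_j$ under consideration, define $\zeta_j$ by the cohomology class of $S^2\lambda$. Then $\zeta_j/S^2\to\mathsf c$, so $t_j$ is comparable to $S$. Each linking $\mathbb{RP}^3$ bounds a part of a fibre of $u$, so $\varphi$ has zero integral over it. The periods of $\varphi$ on $N^{\rm out}$ therefore define $\ell$, as in Remark 4.2. This gives parameters $p\to p_0$.

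We now construct a map $M\to N_p$ in three regions. Fix $k$ and a large $K$.

**The outer region.** Here we use $\iota^{-1}$. On $\{1/2\le r\le1\}$ we interpolate between $\iota^{-1}$ and $z$, which are $o(1)$-close in every $C^n$.

**The neck.** On $\{KS\le r\le1/2\}$ we use $z$. Put $\chi=z_*\varphi-\varphi^p$. By (2.1), (5.3) and (5.4),
$$|\chi|\lesssim o(1)+K^{-11/4},\qquad r^n|\nabla^n\chi|\lesssim o(1)\,r+(S/r)^{11/4}\quad(1\le n\le k).$$
So this region contributes $o(1)+O(K^{-9/4})$ to $\|\chi\|_k$.

**The core.** By Theorem 2.2, each rescaled limit has a *unique* isomorphism with $\mathbb R^3\times E_{\mathsf c}$ which preserves $x$ and is asymptotic to $z$. By (5.3) and oddness, it differs from $z$ by $O(r^{-11/4})$ in scale-invariant norms, where $r$ is measured in the rescaled metric.

For each $x\in T^3$, choose an embedding of $\{|u-x|<10S,\ r<4KS\}$ into $N_p$ which approximates this isomorphism. After rescaling, these embeddings preserve the $G_2$-structures up to $o(1)$ in $C^k$. By the uniqueness of the isomorphism, they agree on overlaps up to $o(1)$ in $C^{k+1}$. Patch them using a partition of unity on $T^3$ at scale $S$ and the Riemannian centre of mass. Then interpolate with $z$ on $\{KS\le r\le2KS\}$. Since $w\gtrsim K^{-1/2}$ on $\{r\le2KS\}$, this region also contributes $o(1)+O(K^{-9/4})$.

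Carry this out at all twelve tori. The resulting map $M\to N_p$ is a local diffeomorphism of compact manifolds. It has one sheet over $N^{\rm out}$, so it is a diffeomorphism. Let $\Psi$ be its inverse. Letting $K$ and $k$ tend to infinity slowly, we get $\|\Psi^*\varphi-\varphi^p\|_k\to0$ for every $k$. Finally, $\Psi^*\varphi$ and $\varphi^p$ have the same periods by the choice of $p$, so they are cohomologous by Remark 4.2. ∎

## References

- [And90] M. T. Anderson, Convergence and rigidity of manifolds under Ricci curvature bounds, *Invent. Math.* 102 (1990).
- [And92] M. T. Anderson, The $L^2$ structure of moduli spaces of Einstein metrics on 4-manifolds, *Geom. Funct. Anal.* 2 (1992).
- [BKN89] S. Bando, A. Kasue, H. Nakajima, On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth, *Invent. Math.* 97 (1989).
- [CC96] J. Cheeger, T. H. Colding, Lower bounds on Ricci curvature and the almost rigidity of warped products, *Ann. of Math.* 144 (1996).
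- [CC97] J. Cheeger, T. H. Colding, On the structure of spaces with Ricci curvature bounded below I, *J. Differential Geom.* 46 (1997).
- [CGH25] D. Crowley, S. Goette, T. Hertl, Path components of $G_2$-moduli spaces may be non-aspherical, preprint (2025).
- [CN15] J. Cheeger, A. Naber, Regularity of Einstein manifolds and the codimension 4 conjecture, *Ann. of Math.* 182 (2015).
- [CR21] R. J. Conlon, F. Rochon, New examples of complete Calabi–Yau metrics on $\mathbb C^n$ for $n\ge3$, *Ann. Sci. Éc. Norm. Supér.* 54 (2021).
- [DK81] D. DeTurck, J. Kazdan, Some regularity theorems in Riemannian geometry, *Ann. Sci. Éc. Norm. Supér.* 14 (1981).
- [Don17] S. Donaldson, Adiabatic limits of co-associative Kovalev–Lefschetz fibrations, in *Algebra, Geometry, and Physics in the 21st Century*, Birkhäuser (2017).
- [GT01] D. Gilbarg, N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer (2001).
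- [Her26] T. Hertl, Fibrewise orbifold resolutions with applications to $G_2$-moduli spaces, arXiv:2606.21128.
- [Hit00] N. Hitchin, The geometry of three-forms in six and seven dimensions, arXiv:math/0010054.
- [JK21] D. Joyce, S. Karigiannis, A new construction of compact torsion-free $G_2$-manifolds by gluing families of Eguchi–Hanson spaces, *J. Differential Geom.* 117 (2021).
- [JN21] W. Jiang, A. Naber, $L^2$ curvature bounds on manifolds with bounded Ricci curvature, *Ann. of Math.* 193 (2021).
- [Joy96] D. Joyce, Compact Riemannian 7-manifolds with holonomy $G_2$, I and II, *J. Differential Geom.* 43 (1996).
- [Joy00] D. Joyce, *Compact Manifolds with Special Holonomy*, Oxford University Press (2000).
- [Kro89] P. B. Kronheimer, A Torelli-type theorem for gravitational instantons, *J. Differential Geom.* 29 (1989).
- [KT87] R. Kobayashi, A. N. Todorov, Polarized period map for generalized K3 surfaces and the moduli of Einstein metrics, *Tohoku Math. J.* 39 (1987).
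- [Lan24] T. Langlais, On the incompleteness of $G_2$-moduli spaces along degenerating families of $G_2$-manifolds, arXiv:2405.02943.
- [Li19] Y. Li, A new complete Calabi–Yau metric on $\mathbb C^3$, *Invent. Math.* 217 (2019).
- [LM26] T. Langlais, V. F. Majewski, Degenerations of exotic Calabi–Yau metrics through Atiyah's flop, arXiv:2609.08978.
- [LM85] R. B. Lockhart, R. C. McOwen, Elliptic differential operators on noncompact manifolds, *Ann. Scuola Norm. Sup. Pisa* 12 (1985).
- [LY86] P. Li, S.-T. Yau, On the parabolic kernel of the Schrödinger operator, *Acta Math.* 156 (1986).
- [Maj25] V. F. Majewski, Spin(7)-orbifold resolutions, arXiv:2509.16057.
- [Ozu22] T. Ozuch, Noncollapsed degeneration of Einstein 4-manifolds, I and II, *Geom. Topol.* 26 (2022).
- [Pla20] D. Platt, Existence of torsion-free $G_2$-structures on resolutions of $G_2$-orbifolds using weighted Hölder norms, arXiv:2011.00482.
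- [SW60] E. M. Stein, G. Weiss, On the theory of harmonic functions of several variables I, *Acta Math.*  103 (1960).
- [Sze19] G. Székelyhidi, Degenerations of $\mathbb C^n$ and Calabi–Yau metrics, *Duke Math. J.* 168 (2019).
- [Sze20] G. Székelyhidi, Uniqueness of some Calabi–Yau metrics on $\mathbb C^n$, *Geom. Funct. Anal.* 30 (2020).
- [Tau14] C. H. Taubes, The zero loci of $\mathbb Z/2$ harmonic spinors in dimension 2, 3 and 4, arXiv:1407.6206.
- [Wal13] T. Walpuski, $G_2$-instantons on generalised Kummer constructions, *Geom. Topol.* 17 (2013).
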